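\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[colorlinks,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[nameinlink,capitalise]{cleveref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{Vol}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[The Giant Nodal Component]{Uniqueness of the Giant Nodal Component of Berry's Random Wave Model in High Dimension}
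\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every sufficiently large dimension $d$, Berry's random wave model is shown to have exactly two unbounded nodal domains and exactly one unbounded nodal hypersurface, the diameters of all other components having exponential tails. This proves, in high dimension, the picture conjectured by Sarnak. Uniqueness of the giant component is also obtained for levels up to $(2-\epsilon)\sqrt d$, for common zeros of up to $(\frac12-\epsilon)d$ independent waves, for random spherical harmonics and for monochromatic random waves on arbitrary closed manifolds.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Berry's model with frequency $\lambda>0$ is the stationary centered Gaussian field $u_\lambda$ on $\R^d$ such that
\begin{equation}\label{eq:cov}
    E[u_\lambda(x)u_\lambda(x')]=j_d(\lambda|x-x'|),\qquad
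    j_d(|x|)=\int_{S^{d-1}}e^{ix\cdot\omega}d\sigma(\omega),
\end{equation}
where $\sigma$ is the uniform probability on the unit sphere. Its samples solve $\Delta u+\lambda^2u=0$. It is the local limit of random spherical harmonics and, conjecturally, of the eigenfunctions of chaotic systems \cite{Berry}.

Local functionals of this field, such as the volume of $\set{u_\lambda>0}$ in a large ball, are accessible through Wiener chaos \cite{NPR,MN}, and the last missing Central Limit Theorems for its Hermite functionals were recently proved by Grotto \cite{Grotto}. Such functionals say how large the sets $\set{u_\lambda>0}$, $\set{u_\lambda<0}$ and $\set{u_\lambda=0}$ are, but not how they are connected. In the plane all their components are expected to be bounded \cite{BS}, and zero is known to be the critical level \cite{MRV}. For $d\geq3$ the expected picture is very different. In the simulations of Barnett and Jin reported in \cite{SW}, a single nodal component runs through the whole sample. Sarnak conjectured that the zero level is supercritical, so that \emph{one giant nodal hypersurface separates two giant nodal domains, and all other components are small} (see \cite[Section 1.2]{BMW}).

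We refer to \cite{Beliaev} for a survey of Gaussian percolation and recall only the closest results. For positively correlated fields with fast decay, an unbounded nodal hypersurface exists in every dimension $d\geq3$ by the work of Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV}. Severo \cite{Severo} proved its uniqueness for a class including the Bargmann-Fock field, replacing the finite energy property in the argument of Burton and Keane \cite{BK} with Cameron-Martin shifts. For Berry's model, Muirhead \cite{Muirhead} showed that the critical level is finite. The methods of \cite{DRRV,Severo} do not apply to \eqref{eq:cov}. The covariance changes sign and is not even square integrable, and the Cameron-Martin space contains no nonzero function that is integrable or nonnegative. There is thus no evident way of joining two unbounded components by a local modification. The main result of this paper is that the conjectured picture nevertheless holds when $d$ is large.

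\begin{theorem}\label{thm:nodal}
    There are constants $d_0,c>0$ such that, for every $d\geq d_0$, almost surely each of the sets
    \begin{equation*}
        \set{u_1>0},\qquad \set{u_1<0},\qquad \set{u_1=0}
    \end{equation*}
    has exactly one unbounded connected component. The probability that the unit ball meets any other component of these sets is at most $e^{-cd^2}$.
\end{theorem}

In particular each of the two unbounded nodal domains has density at least $\frac12-e^{-cd^2}$.

The proof does not rely on the fact that a hypersurface separates space, and it gives a more general statement. Let
\begin{equation*}
    \mathfrak s(a)=\frac1{2\pi}\int_a^2\sqrt{4-t^2}\,dt
\end{equation*}
be the tail of the semicircle law. Throughout the paper we fix
\begin{equation*}
    0<a<2,\qquad 0<\theta<\mathfrak s(a).
\end{equation*}
For a map $G$ from a $d$-dimensional space to $\R^k$, we denote by $\cA(G)$ the family of level sets $\set{G=y}$ with $|y|<a\sqrt d$. When $k=1$ we also include in $\cA(G)$ the sets $\set{G>y}$ and $\set{G<y}$, for the same values of $y$.

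\begin{theorem}\label{thm:main}
    There are $d_0,c>0$, depending only on $a$ and $\theta$, with the following property. Let $d\geq d_0$ and $1\leq k\leq\theta d$, and let $U:\R^d\to\R^k$ consist of $k$ independent copies of $u_1$.
    \begin{enumerate}
        \item Almost surely, every $A\in\cA(U)$ has exactly one unbounded component.
        \item Outside an event of probability $e^{-cd^2}$, no $A\in\cA(U)$ has a bounded component meeting $B_1$.
        \item There is $C_d<\infty$ such that, for every $R>0$ and outside an event of probability at most $C_de^{-R/C_d}$, no $A\in\cA(U)$ has a bounded component of diameter larger than $R$ meeting $B_1$.
    \end{enumerate}
\end{theorem}

\cref{thm:nodal} is the case $k=1$, $y=0$. For $k=1$ any $a<2$ is allowed, so uniqueness holds simultaneously at all levels up to $(2-\epsilon)\sqrt d$ in absolute value. Since $\mathfrak s(0)=\frac12$, the zero set may have any codimension up to $(\frac12-\epsilon)d$. The case $k=2$ is the set of phase singularities of the complex wave \cite{BD}, whose percolation in $d=3$ has been studied numerically \cite{TD}. For $k\geq2$ we do not know of an earlier proof even of the existence of an unbounded component.

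The estimates are local and stable under perturbations of the covariance, so they also apply to compact manifolds. Let $M$ be a smooth, closed, connected Riemannian manifold of dimension $d$, and let $f_\lambda$ be one of the following fields:
\begin{itemize}
    \item[(a)] the Gaussian spherical harmonic of degree $\lambda$ and unit variance, if $M$ is the round sphere $S^d$;
    \item[(b)] the monochromatic random wave
    \begin{equation*}
        f_\lambda=\sqrt{\frac{\vol M}{N}}\sum_{\lambda-\eta<\lambda_j\leq\lambda}\gamma_j\varphi_j,
        \qquad \frac{\eta}{\log\lambda}\to\infty,\quad \frac{\eta\log^2\lambda}{\lambda}\to0,
    \end{equation*}
    for any $M$. Here $\varphi_j$ is an orthonormal basis with $-\Delta\varphi_j=\lambda_j^2\varphi_j$, the $\gamma_j$ are independent standard Gaussians, and $N$ is the number of summands.
\end{itemize}

\begin{theorem}\label{thm:manifold}
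    Let $d\geq d_0$ and $1\leq k\leq\theta d$, and let $F_\lambda$ consist of $k$ independent copies of $f_\lambda$. For $\lambda$ large, the following holds outside an event of probability $\lambda^{-d}$. Every $A\in\cA(F_\lambda)$ has a component that comes within distance $C_d\frac{\log\lambda}\lambda$ of every point of $M$, and all its other components have diameter at most $C_d\frac{\log\lambda}\lambda$.

    For $k=1$ and $\lambda$ large, the expected volume of the complement of the two giant nodal domains is at most $e^{-cd^2}\vol M$.
\end{theorem}

The constant $d_0$ is large and we do not compute it. The paper does not settle uniqueness in low dimensions, in particular in $d=3$.

The argument replaces local surgery with a deterministic construction. Up to a multiple of the identity, the Hessian of Berry's model is a GOE matrix, so it has many large eigenvalues of both signs except with probability $e^{-cd^2}$. This beats the number of essentially different points in a ball of radius polynomial in $d$, which is $e^{O(d\log d)}$. Hence in a typical ball the field is a saddle at \emph{every} point where its value is not too large. In \cref{sec:local} we show that any connected set in such a ball can be pushed onto a level set without being torn. In \cref{sec:bad} we prove that the exceptional balls form small clusters despite the long memory of the field, and in \cref{sec:giant} we deduce the theorems. Two estimates on the law of the field are postponed to \cref{sec:gaussian}.

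Several ingredients come from earlier work. The rarity of Hessians with unbalanced signature was used by Gayet and Welschinger \cite{GW} to bound Betti numbers of random nodal sets, and $2\sqrt d$ is the analogue of the threshold energy of spherical spin glasses \cite{ABC}. Second order steps orthogonal to the gradient appear in the optimization algorithms of Subag \cite{Subag} and Montanari and Subag \cite{MS}. These move one point, whereas here all admissible steps are taken at once in order to preserve connectedness. The dyadic decomposition of paths in \cref{sec:bad} follows the coarse graining of Goswami, Rodriguez and Severo \cite{GRS} for the Gaussian free field.

Connectivity is invariant under scaling, so from now on $U$ consists of copies of $u_{\sqrt d}$, with covariance $K(x)=j_d(\sqrt d|x|)$. The dimension is always large in terms of $a$ and $\theta$. Constants $c,C$ depend only on $a$ and $\theta$, while $C_d$ may also depend on $d$. We write $B(x,r)$ for closed balls and $B_r=B(0,r)$. A \emph{continuum} is a nonempty compact connected set. The eigenvalues of a symmetric matrix $S$ are $\mu_1(S)\geq\dots\geq\mu_d(S)$, and $|S|_F$ is its Frobenius norm.

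\section{Local Connectivity}\label{sec:local}

This Section is deterministic. For a smooth map $G$ with values in $\R^k$ and a unit vector $e\in\R^k$, set
\begin{equation*}
    G_e=e\cdot G,\qquad W_e(x)=\nabla^2G_e(x)+G_e(x)I.
\end{equation*}
Let $\norm{\nabla^jG(x)}$ be the maximum of $|\partial_{v_1}\cdots\partial_{v_j}G_e(x)|$ over unit vectors $e,v_1,\dots,v_j$.

\begin{lemma}[Deformation]\label{lem:deformation}
    Let $\Gamma\subset\R^d$ be a continuum, $\Omega$ its closed $6d^2$-neighborhood, and $|y|\leq d$. Assume that on $\Omega$
    \begin{equation*}
        \norm{\nabla^jG}\leq d\quad\text{for }0\leq j\leq3,\qquad
        \mu_{k+2}(W_e)\geq|y|+2\quad\text{for all }e.
    \end{equation*}
    Then there is a continuum $\Gamma'\subset\Omega\cap\set{G=y}$ that contains $\Gamma\cap\set{G=y}$.
\end{lemma}

\begin{proof}
    Let $r(x)=|y-G(x)|\leq2d$. If $r(x)>0$, put $e=e(x)=(y-G(x))/r(x)$. Then
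    \begin{equation*}
        G_e(x)=e\cdot y-r(x)\leq|y|,
    \end{equation*}
    so the matrix $H(x)=\nabla^2G_e(x)$ has at least $k+2$ eigenvalues in $[2,\infty)$. Let $V(x)$ be the corresponding spectral subspace, and let $\Sigma(x)$ be the unit sphere of $V(x)\cap\ker DG(x)$. The latter space has dimension at least $2$, so $\Sigma(x)$ is a continuum. If $r(x)=0$, put $\Sigma(x)=S^{d-1}$.

    The set $\set{(x,v):x\in\Omega,\ v\in\Sigma(x)}$ is closed. There is nothing to check at points where $r=0$. On $\set{r>0}$ it is defined by the equations
    \begin{equation*}
        |v|=1,\qquad DG(x)v=0,\qquad (2I-H(x))_+v=0,
    \end{equation*}
    which are continuous in $(x,v)$.

    Define the step $t(x)=(r(x)/d^3)^{1/2}\leq\sqrt2/d$. We claim that, if $v\in\Sigma(x)$ and the segment from $x$ to $x+t(x)v$ lies in $\Omega$, then
    \begin{equation}\label{eq:contraction}
        r(x+t(x)v)^2\leq(1-d^{-3})\,r(x)^2.
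    \end{equation}
    We may assume $r=r(x)>0$. Since $DG(x)v=0$, the increment $w=G(x+tv)-G(x)$ differs from $\frac{t^2}2\partial_v^2G(x)$ by at most $dt^3/6\leq t^2/4$. Moreover $e\cdot\partial_v^2G(x)\geq2$ and $|\partial_v^2G(x)|\leq d$. Therefore $e\cdot w\geq\frac34t^2$ and $|w|\leq dt^2$, and
    \begin{equation*}
        |re-w|^2\leq r^2-\tfrac32rt^2+d^2t^4=r^2\left(1-\tfrac32d^{-3}+d^{-4}\right),
    \end{equation*}
    which gives \eqref{eq:contraction}.

    Now let $\Gamma_0=\Gamma$ and
    \begin{equation*}
        \Gamma_{i+1}=\set{x+t(x)v:\ x\in\Gamma_i,\ v\in\Sigma(x)}.
    \end{equation*}
    By induction and \eqref{eq:contraction}, on $\Gamma_i$ one has $r\leq2d(1-d^{-3})^{i/2}$ and $t\leq\frac{\sqrt2}d(1-d^{-3})^{i/4}$. The last bounds sum to at most $4\sqrt2d^2<6d^2$, so the construction never leaves $\Omega$.

    If $\Gamma_i$ is a continuum, the compact set $\set{(x,v):x\in\Gamma_i,\ v\in\Sigma(x)}$ projects onto it with connected fibers, and is therefore connected. Its continuous image $\Gamma_{i+1}$ is again a continuum. Points with $r=0$ do not move, so every $\Gamma_i$ contains $\Gamma\cap\set{G=y}$. A subsequence of the $\Gamma_i$ converges in the Hausdorff metric, and its limit $\Gamma'$ is a continuum on which $r=0$.
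\end{proof}

We now encode the hypotheses of \cref{lem:deformation} in a Lipschitz functional. Fix $b\in(a,2)$ with $\theta<\mathfrak s(b)$, and define
\begin{equation*}
    D(S)=\Big(\sum_{i\geq k+2}\big(\mu_i(S)-b\sqrt d\big)_+^2\Big)^{1/2}.
\end{equation*}
By the Hoffman-Wielandt inequality, $|D(S)-D(S')|\leq|S-S'|_F$. Let $L=d^3$ and
\begin{equation*}
    \Psi_z(G)=\max_{x\in B(z,3L),\ |e|=1,\ 0\leq j\leq3}\ \max\set{\kappa d-D(W_e(x)),\ \norm{\nabla^jG(x)}},
\end{equation*}
where $\kappa\in(0,1)$ depends only on $a,\theta$ and is chosen in \cref{lem:gaussian} below. Tile $\R^d$ by the closed cubes of diameter $L$ centered at the points of $Ld^{-1/2}\Z^d$. The cube with center $z$ is \emph{bad} if $\Psi_z(G)\geq\kappa d$, and \emph{good} otherwise.

\begin{lemma}[Good Cubes]\label{lem:good}
    If the cube with center $z$ is good, then every $A\in\cA(G)$ meets $B(z,L)$, and $A\cap B(z,2L)$ lies in a single component of $A\cap B(z,3L)$.
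\end{lemma}

\begin{proof}
    On $B(z,3L)$ we have $\norm{\nabla^jG}\leq d$ and $D(W_e)>0$, hence $\mu_{k+2}(W_e)>b\sqrt d\geq a\sqrt d+2$. As $6d^2\leq L$, \cref{lem:deformation} applies to $\Gamma=\set z$ and to $\Gamma=B(z,2L)$, for every $|y|\leq a\sqrt d$. This proves the statement for these level sets.

    Let $k=1$ and $A=\set{G>y}$. The set $A$ meets $B(z,L)$ because $\set{G=a\sqrt d}$ does. Given $p,q\in A\cap B(z,2L)$, choose $y'\in(y,a\sqrt d)$ smaller than $G(p)$ and $G(q)$. If the segment $[p,q]$ avoids $\set{G=y'}$, it lies in $A$. Otherwise its first and last points on $\set{G=y'}$ are joined by a continuum in $\set{G=y'}\cap B(z,3L)$, and the two remaining pieces of the segment lie in $A$. The case $A=\set{G<y}$ is symmetric.
\end{proof}

\section{Bad Cubes}\label{sec:bad}

In this Section we show that bad cubes form small clusters. Let $\cL_z$ be the family of linear functionals
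\begin{equation*}
    h\mapsto\partial_{v_1}\cdots\partial_{v_j}h_e(x),\qquad
    h\mapsto\tr\big(S(\nabla^2h_e(x)+h_e(x)I)\big),
\end{equation*}
where $x\in B(z,3L)$, $0\leq j\leq3$, the vectors $e,v_i$ have unit length, and $S$ is symmetric with $|S|_F=1$. By construction,
\begin{equation}\label{eq:lipschitz}
    |\Psi_z(G+h)-\Psi_z(G)|\leq\sup_{\phi\in\cL_z}|\phi(h)|.
\end{equation}
All that we need to know about Berry's model is contained in the next statement, which is proved in \cref{sec:gaussian}.

\begin{lemma}\label{lem:gaussian}
    There is $\kappa\in(0,1)$ such that, for $d$ large and $1\leq k\leq\theta d$:
    \begin{enumerate}
        \item $E\Psi_z(U)\leq\kappa d/4$;
        \item $\var\phi(U)\leq15$ for $\phi\in\cL_z$;
        \item $|\cov(\phi(U),\phi'(U))|\leq Cd^5r^{-2}$ for $\phi\in\cL_z$ and $\phi'\in\cL_{z'}$, if $B(z,3L)$ and $B(z',3L)$ are at distance at least $r>0$.
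    \end{enumerate}
\end{lemma}

For $n\geq0$ define the scales
\begin{equation*}
    \rho_n=200\cdot2^nL,\qquad R_n=100\rho_n.
\end{equation*}
Let $G$ be a smooth centered Gaussian field on $B_{2R_n}$, with $k$ independent components of covariance $\tilde K$. We call $G$ \emph{$n$-admissible} if
\begin{equation}\label{eq:admissible}
    \big|\partial_x^\alpha\partial_{x'}^\beta\big(\tilde K(x,x')-K(x-x')\big)\big|\leq2^{-n}\delta_0,
    \qquad x,x'\in B_{2R_n},\quad|\alpha|,|\beta|\leq4,
\end{equation}
where the small constant $\delta_0=\delta_0(d,a,\theta)>0$ is chosen in the proof below. Berry's model is $n$-admissible for every $n$, and an $n$-admissible field is $m$-admissible for $m\leq n$.

Let $Z_n$ be the set of points of $B_{R_n}$ that belong to a bad cube. Let $E_0$ be the event that $Z_0$ is empty and, for $n\geq1$, let $E_n$ be the event that all components of $Z_n$ have diameter at most $\rho_n$.

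\begin{proposition}\label{prop:bad}
    If $G$ is $n$-admissible, then $P(E_n^c)\leq\exp(-cd^22^n)$.
\end{proposition}

\begin{proof}
    \emph{Decomposition of paths.} Let
    \begin{equation*}
        r_0=L,\qquad r_j=2r_{j-1}+g_j,\qquad g_j=100\cdot2^jL/j^2.
    \end{equation*}
    Then $r_j\leq166\cdot2^jL$ and $g_j\geq88L$. Call a path a \emph{$j$-path} if it starts at a point $p$, stays in $B(p,r_j)$, and ends at a point $q$ with $|p-q|=r_j$. For $j\geq1$, a $j$-path contains two $(j-1)$-paths. The first runs from $p$ until it reaches distance $r_{j-1}$ from $p$. The second runs backwards from $q$ until it reaches distance $r_{j-1}$ from $q$. These two subpaths are at distance at least $g_j$ from each other.

    Iterating, an $n$-path in $B_{R_n}$ produces a binary tree of subpaths with $2^n$ leaves. Label each $j$-path of the tree by a point of $2^jLd^{-1/2}\Z^d$ within distance $2^{j-1}L$ of its starting point. For a leaf, take the center of a cube containing the starting point. Let $\cT_n$ be the family of all sets of leaf labels that can arise in this way, and let $\cT_0$ consist of the singletons $\set z$ for the cubes that meet $B_{R_0}$. These families are deterministic.

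    The labels of the children of a $j$-path lie within $\rho_j$ of its own label, and the label of the root lies in $B_{R_n+\rho_n}$. Each of the fewer than $2^{n+1}$ labels thus has at most $(C\sqrt d)^d\leq d^d$ possible values once the label of its parent, if any, is known. Hence
    \begin{equation}\label{eq:entropy}
        |\cT_n|\leq d^{2d2^n}.
    \end{equation}
    Moreover, let $z\in T\in\cT_n$. For each $1\leq j\leq n$ there are $2^{j-1}$ leaves $z'$ whose last common ancestor with $z$ is a $j$-path, and for these
    \begin{equation}\label{eq:separation}
        \dist\big(B(z,3L),B(z',3L)\big)\geq g_j-7L\geq g_j/2.
    \end{equation}
    The set $Z_n$ is a finite union of compact convex sets, so its components are path connected. If $n\geq1$ and $E_n$ fails, then $Z_n$ contains an $n$-path. Thus, for every $n\geq0$, on $E_n^c$ there is $T\in\cT_n$ consisting of centers of bad cubes.

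    \emph{Choice of $\delta_0$.} We first require that \eqref{eq:admissible} imply $E\Psi_z(G)\leq\kappa d/2$ for all cubes meeting $B_{R_n}$. To see that this is possible, translate $z$ to the origin and consider Gaussian fields whose covariances converge to that of $U$ on $B_{4L}$, with four derivatives in each variable. Their $W^{4,p}(B_{3L})$ norms have bounded moments for every $p$. By Sobolev embedding they converge to $U$ in law in $C^3(B_{3L})$, with uniformly integrable norms. As $\Psi_0$ is Lipschitz on this space, its expectations converge, and \cref{lem:gaussian}(1) applies.

    Second, \eqref{eq:admissible} changes the covariance of two functionals in the families $\cL_z$ by at most $C_d2^{-n}\delta_0$. We require that $C_d\delta_0\leq1$.

    \emph{Concentration.} Fix $T\in\cT_n$ and choose any $\phi_z\in\cL_z$ for $z\in T$. By \cref{lem:gaussian} and \eqref{eq:separation}, the absolute row sums of the covariance matrix of $(\phi_z(G))_{z\in T}$ are at most
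    \begin{equation*}
        15+Cd^5\sum_{j\geq1}\frac{2^j}{g_j^2}+1
        \leq16+\frac Cd\sum_{j\geq1}\frac{j^4}{2^j}\leq17.
    \end{equation*}
    The norm of this matrix is then at most $17$. This means that $\sum_{z\in T}\phi_z(h)^2\leq17\norm h_{\mathcal H}^2$ for every $h$ in the Cameron-Martin space $\mathcal H$ of $G$. By \eqref{eq:lipschitz} and the Cauchy-Schwarz inequality, $\Phi=\sum_{z\in T}\Psi_z$ satisfies
    \begin{equation*}
        |\Phi(G+h)-\Phi(G)|\leq(17\cdot2^n)^{1/2}\norm h_{\mathcal H}.
    \end{equation*}
    If all cubes of $T$ are bad, then $\Phi(G)\geq2^n\kappa d\geq E\Phi(G)+2^n\kappa d/2$. By Gaussian concentration \cite{Ledoux}, this has probability at most $\exp(-2^n\kappa^2d^2/136)$. A union bound and \eqref{eq:entropy} give
    \begin{equation*}
        P(E_n^c)\leq\exp\left(2^n\left(2d\log d-\kappa^2d^2/136\right)\right),
    \end{equation*}
    which is the claim for $d$ large.
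\end{proof}

\section{Giant Components}\label{sec:giant}

We now combine \cref{lem:good} and \cref{prop:bad}, first in a ball and then globally.

\begin{lemma}[Local Uniqueness]\label{lem:unique}
    On $E_n$, for every $A\in\cA(G)$ there is a component $\cC_n$ of $A\cap B_{2R_n}$ such that:
    \begin{enumerate}
        \item $\cC_n$ contains every connected subset of $A\cap B_{R_n}$ of diameter larger than $2\rho_n$;
        \item $\cC_n$ comes within distance $4\rho_n$ of every point of $B_{R_n}$.
    \end{enumerate}
    On $E_0$, the component $\cC_0$ contains the whole of $A\cap B_{R_0}$.
\end{lemma}

\begin{proof}
    Write $X=B_{R_n}$ and $\rho=\rho_n$. We first find a connected set $O\subset X\setminus Z_n$ that meets every connected subset of $X$ of diameter larger than $2\rho$. If $Z_n$ is empty, take $O=X$.

    Otherwise let $Y_1,\dots,Y_m$ be the components of $Z_n$. Each $Y_i$ lies in a ball $b_i$ of radius $\rho$, and $X\setminus b_i$ is connected. Let $O_i$ be the component of $X\setminus Y_i$ containing $X\setminus b_i$. Then $\hat Y_i=X\setminus O_i$ is a continuum with $Y_i\subset\hat Y_i\subset b_i$.

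    Any two of these continua are nested or disjoint. Indeed, for $i\neq j$ the set $Y_j$ lies either in $\hat Y_i$ or in $O_i$. If $Y_j\subset\hat Y_i$, the connected set $O_i$ avoids $Y_j$ and meets $X\setminus b_j$, so $O_i\subset O_j$. The same applies with $i,j$ exchanged. In the remaining case $Y_j\subset O_i$ and $Y_i\subset O_j$. Then $\hat Y_j$ is connected, avoids $Y_i$ and meets $O_i$, so $\hat Y_j\subset O_i$.

    Let $O=\bigcap_iO_i$. Its complement in $X$ is a finite disjoint union of compact sets of diameter at most $2\rho$, so $O$ meets every connected set of larger diameter. Since $H_1(X)=0$, the Mayer-Vietoris sequence shows that if two disjoint closed subsets of $X$ each fail to separate two given points, so does their union. By induction, any two points of $O$ are joined by a path in $X\setminus Z_n$. Such a path stays in every $O_i$, so $O$ is connected.

    All cubes meeting $O$ are good. By \cref{lem:good}, for such a cube with center $z$ the nonempty set $A\cap B(z,2L)$ lies in one component $\cC(z)$ of $A\cap B_{2R_n}$. If two of these cubes touch, their centers satisfy $|z-z'|\leq L$. A point of $A\cap B(z,L)$ then belongs to $B(z',2L)$, so $\cC(z)=\cC(z')$. As $O$ is connected, all the $\cC(z)$ coincide with one component $\cC_n$, which contains $A\cap O$. This proves (1) and the last assertion. Finally, every point of $X$ is within $3\rho$ of $O$, and every point of $O$ is within $2L\leq\rho$ of $\cC_n$, which proves (2).
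\end{proof}

Two remarks will be used below. First, $\cC_n$ has diameter at least $2R_n-8\rho_n>2\rho_{n+1}$ and lies in $B_{2R_n}=B_{R_{n+1}}$. Therefore
\begin{equation}\label{eq:nested}
    \cC_n\subset\cC_{n+1}\qquad\text{on }E_n\cap E_{n+1}.
\end{equation}
Second, let $A$ be open or closed, and suppose that the component of $p$ in $A$ leaves $B(p,r)$. Then $A\cap B(p,r)$ contains a connected set joining $p$ to the boundary of this ball. For open sets this follows from path connectedness, and for closed sets it is the boundary bumping theorem.

\begin{proof}[Proof of \cref{thm:nodal,thm:main}]
    By \cref{prop:bad}, after decreasing $c$,
    \begin{equation}\label{eq:allscales}
        P\Big(\bigcup_{m\geq n}E_m^c\Big)\leq\exp(-cd^22^n),\qquad n\geq0.
    \end{equation}
    Suppose that $E_m$ holds for all $m\geq n$, and let $A\in\cA(U)$. By \eqref{eq:nested}, the sets $\cC_m$ with $m\geq n$ lie in one unbounded component $\cC_\infty$ of $A$.

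    Consider a component of $A$ that meets $B_{R_m/2}$ and has diameter larger than $10\rho_m$, for some $m\geq n$. By the second remark, it contains a connected subset of $B_{R_m}$ of diameter at least $5\rho_m$. By \cref{lem:unique} it is therefore equal to $\cC_\infty$.

    This applies to any unbounded component once $m$ is large, which together with \eqref{eq:allscales} proves (1). Taking $m=n$, every bounded component meeting $B_1$ has diameter at most $10\rho_n=2000\cdot2^nd^3$, which gives (3). If $n=0$, then $A\cap B_{R_0}\subset\cC_\infty$, which gives (2). Returning from frequency $\sqrt d$ to frequency $1$ preserves (1) and (2), and only changes $C_d$ in (3).
\end{proof}

\begin{proof}[Proof of \cref{thm:manifold}]
    Choose $n$ with $\log\lambda\leq2^n<2\log\lambda$, so that $R_n\leq C_d\log\lambda$. For $p\in M$ identify $T_pM$ isometrically with $\R^d$, and consider
    \begin{equation*}
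        G^p(x)=F_\lambda\big(\exp_p(\sqrt d\,x/\lambda)\big),\qquad x\in B_{2R_n}.
    \end{equation*}
    We check that the left-hand side of \eqref{eq:admissible} is $o(1/\log\lambda)$ uniformly in $p$, so that $G^p$ is $n$-admissible for $\lambda$ large. After multiplying distances by $\lambda/\sqrt d$, the squared Riemannian distance in these coordinates is $|x-x'|^2+O(\lambda^{-2}\log^4\lambda)$, together with its derivatives.

    In case (a), Laplace's integral for Gegenbauer polynomials expresses the covariance at distance $\vartheta$ as
    \begin{equation*}
        \int_{S^{d-1}}(\cos\vartheta+i\omega_1\sin\vartheta)^\lambda d\sigma(\omega).
    \end{equation*}
    For $\vartheta=t/\lambda$ with $|t|=O(\log\lambda)$ and bounded imaginary part, this equals $j_d(t)+O(\lambda^{-1}\log^2\lambda)$. Both functions are even and analytic in $t$, so Cauchy's estimates control the derivatives.

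    In case (b), we use H\"ormander's local Weyl law \cite{Hormander}, in the differentiated form recalled in \cite{CH}. For nearby points $q,q'$,
    \begin{equation*}
        \sum_{\lambda_j\leq\lambda}\varphi_j(q)\varphi_j(q')
        =\frac1{(2\pi)^d}\int_{|\xi|\leq\lambda}j_d\big(|\xi|\dist(q,q')\big)d\xi+\mathcal R_\lambda(q,q'),
    \end{equation*}
    and the derivatives of order $m\geq0$ of $\mathcal R_\lambda$ are $O(\lambda^{d-1+m})$. Subtract the same formula at $\lambda-\eta$ and normalize. The remainders contribute $O(1/\eta)$ to \eqref{eq:admissible}, and replacing $|\xi|$ with $\lambda$ contributes $O(\eta\lambda^{-1}\log\lambda)$. Both terms are $o(1/\log\lambda)$.

    From now on distances on $M$ are multiplied by $\lambda/\sqrt d$. The charts above distort them by a factor $1+o(1)$. Choose $O(\lambda^d)$ points $p_i$ such that the balls of radius $\rho_n$ around them cover $M$. By \cref{prop:bad}, the event $E_n$ holds for all the fields $G^{p_i}$ except with probability $O(\lambda^{d-cd^2})\leq\lambda^{-d}$.

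    On this event let $A\in\cA(F_\lambda)$, and let $\cC^i\subset A$ be the connected set given by \cref{lem:unique} in the chart at $p_i$. By property (2) and the second remark, $\cC^i$ contains a connected set of diameter at least $3\rho_n$ within distance $10\rho_n$ of $p_i$. If $\dist(p_i,p_j)\leq3\rho_n$, this set is also contained in $\cC^j$, by property (1). Since $M$ is connected, all the $\cC^i$ lie in one component of $A$, and this component comes within $6\rho_n$ of every point. Any component of diameter larger than $10\rho_n$ contains a connected set of diameter at least $3\rho_n$ within distance $10\rho_n$ of some $p_i$, so it is the same component. This proves the first assertion.

    For the second, fix $p\in M$. By \cref{prop:bad}, the events $E_0,\dots,E_n$ all hold for $G^p$ except with probability $e^{-cd^2}$. In that case \eqref{eq:nested} shows that the nodal domain of $p$ contains the corresponding set $\cC_n$, whose diameter exceeds $10\rho_n$. Outside a further event of probability $\lambda^{-d}$, it is thus one of the two giant domains. Integrating over $p$ and decreasing $c$ concludes the proof.
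\end{proof}

\section{Gaussian Estimates}\label{sec:gaussian}

It remains to prove \cref{lem:gaussian}. Let $\xi$ be uniformly distributed on the sphere of radius $\sqrt d$, so that $K(x)=Ee^{i\xi\cdot x}$. For every unit vector $e$, the field $U_e$ has covariance $K$.

\emph{Variances.} For a unit vector $v$, the even moments of $\xi\cdot v$ are at most those of a standard Gaussian variable. By H\"older's inequality, the derivatives $\partial_{v_1}\cdots\partial_{v_j}U_e(x)$ have variance at most $15$ for $j\leq3$, and at most $105$ for $j=4$. Moreover
\begin{equation*}
    E[\xi_i\xi_j\xi_l\xi_m]=\frac d{d+2}\left(\delta_{ij}\delta_{lm}+\delta_{il}\delta_{jm}+\delta_{im}\delta_{jl}\right),
\end{equation*}
so the matrix $W=\nabla^2U_e(x)+U_e(x)I$ satisfies
\begin{equation}\label{eq:goe}
    E[W_{ij}W_{lm}]=\frac d{d+2}\left(\delta_{il}\delta_{jm}+\delta_{im}\delta_{jl}-\frac2d\delta_{ij}\delta_{lm}\right).
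\end{equation}
In particular $\var\tr(SW)\leq2|S|_F^2$, and (2) follows.

\emph{The mean of $\Psi_z$.} By \eqref{eq:goe}, $W$ is distributed as $\sqrt{d/(d+2)}$ times the traceless part of a GOE matrix with off-diagonal variance $1$. Choose $b'\in(b,2)$ such that $\tau=(\mathfrak s(b')-\theta)/3$ is positive. By Wigner's theorem \cite{AGZ}, for $d$ large and with probability at least $\frac12$, the matrix $W$ has at least $(\theta+2\tau)d$ eigenvalues larger than $b'\sqrt d$. At least $\tau d$ of them have index $i\geq k+2$. Hence
\begin{equation*}
    ED(W)\geq\kappa d,\qquad\kappa:=\tfrac12(b'-b)\sqrt\tau\in(0,1).
\end{equation*}
Since $D$ is $1$-Lipschitz, Gaussian concentration gives
\begin{equation}\label{eq:pointwise}
    P\big(\kappa d-D(W)\geq t\big)\leq e^{-t^2/4},\qquad t\geq0.
\end{equation}

Let $\Lambda$ be the maximum of $\norm{\nabla^jU(x)}$ over $x\in B(z,3L)$ and $0\leq j\leq3$. For each $j$, this is the supremum of a Gaussian process indexed by $(x,e,v_1,\dots,v_j)$, which ranges in a ball of radius $CL$ in dimension at most $5d$. By the variance bounds above, its canonical distance is bounded both by $C$ and by $C$ times the Euclidean distance. Dudley's entropy bound yields
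\begin{equation*}
    E\Lambda\leq C\sqrt{d\log d}.
\end{equation*}

Take now a $d^{-1/2}$-net of $B(z,3L)\times S^{k-1}$ with at most $e^{Cd\log d}$ points. By \eqref{eq:pointwise}, the maximum of $\kappa d-D(W_e(x))$ over the net has expectation at most $C\sqrt{d\log d}$. Moving $(x,e)$ to the nearest point of the net changes $W_e(x)$ by at most $C\Lambda d^{-1/2}$ in operator norm, hence by at most $C\Lambda$ in Frobenius norm. Altogether
\begin{equation*}
    E\Psi_z(U)\leq C\sqrt{d\log d},
\end{equation*}
which implies (1) for $d$ large.

\emph{Correlations.} Let $\phi,\phi'$ be based at $x,x'$, with unit vectors $e,e'\in\R^k$. Then
\begin{equation*}
    \cov(\phi(U),\phi'(U))=(e\cdot e')\,E\Big[Q(\xi)\overline{Q'(\xi)}e^{i\xi\cdot(x-x')}\Big],
\end{equation*}
where each of $Q,Q'$ has the form $\prod_{l\leq j}(i\xi\cdot v_l)$ or $\tr S-\xi\cdot S\xi$. These are polynomials of degree at most $3$, bounded by $d^{3/2}$ on the sphere.

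Let $s$ be the component of $\xi/\sqrt d$ in the direction of $x-x'$. It has density
\begin{equation*}
    m(s)=c_d(1-s^2)^{(d-3)/2}\quad\text{on }[-1,1],\qquad c_d\leq\sqrt d.
\end{equation*}
The conditional expectation $q(s)$ of $Q\overline{Q'}$ given $s$ is a polynomial of degree at most $6$, bounded by $d^3$ on $[-1,1]$. By Markov's inequality for polynomials, $q'$ and $q''$ are bounded by $Cd^3$. For $d\geq7$, the functions $m$ and $m'$ vanish at $\pm1$, and $m,m',m''$ are bounded by $Cd^{5/2}$. Two integrations by parts then give
\begin{equation*}
    \left|\int_{-1}^1q(s)m(s)e^{i\sqrt d|x-x'|s}ds\right|
    \leq\frac{Cd^{11/2}}{d|x-x'|^2}\leq\frac{Cd^5}{|x-x'|^2},
\end{equation*}
which is (3). \qed

\end{document}
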